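\documentclass{amsart}
\usepackage{amsmath, amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\def\AA{\mathbb{A}}
\def\PP{\mathbb{P}}
\def\NN{\mathbb{N}}
\def\ZZ{\mathbb{Z}}
\def\QQ{\mathbb{Q}}
\def\UU{\mathcal{U}}
\def\pol{\operatorname{Pol}}
\def\wt{\operatorname{wt}}
\def\ord{\operatorname{ord}}

\begin{document}

\title{Hilbert irreducibility along orbits of polynomial maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Hilbert's irreducibility theorem is shown to hold along every infinite orbit of a H\'enon map over a number field, and along the solutions of a class of non-linear recurrences of arbitrary order.
For an endomorphism of an affine surface whose dynamical degree exceeds its topological degree, the times at which a generic orbit lifts to a rational point of a given finite cover consist of finitely many arithmetic progressions and a set of Banach density zero.
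The analogue of Pisot's root conjecture for H\'enon maps is a consequence.
\end{abstract}

\maketitle

\section{Introduction and preliminaries}

We study the arithmetic of a single orbit $x_n=f^n(x)$ of a polynomial map $f:X\to X$ over a number field $k$. The question is how often $x_n$ can lift to a $k$-rational point of a given finite cover of $X$.
Its simplest instance is this: if $g$ is a polynomial and $g(x_n)$ is a perfect square for every $n$, must some algebraic identity be responsible?
More generally, does Hilbert's irreducibility theorem remain true when one may only specialise at the points of one orbit?

Answers are known in two settings.
When $f$ is linear the first question is Pisot's $d$-th root conjecture, proved by Zannier~\cite{z00}; earlier, Corvaja and Zannier~\cite{cz98} had treated power sums with a dominant root.
This grew into irreducibility theorems for Zariski dense subgroups of tori and abelian varieties~\cite{fz,z10,cdjlz}, whose proofs rest on torsion points and Kummer theory.
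When $X$ is the projective line and $\deg f\geq2$, Cahn, Jones and Spear~\cite{cjs} conjectured that the times at which an orbit lifts form finitely many arithmetic progressions, up to a finite set. For covers of the line by itself this {\em arithmetic dynamical Mordell--Lang conjecture} was proved by Pakovich~\cite{pakovich}, using Faltings' theorem.
There are also results on the Hilbert property of surfaces, such as~\cite{cz17,coccia,gm}, but these concern the set of all rational or integral points, and move along fibrations.
We know of no earlier irreducibility theorem for a single orbit, in dimension at least two, of a map unrelated to an algebraic group.

We prove such theorems here.
If $f$ is a H\'enon map, $x$ is any non-periodic rational point, and $P(x,T)$ is an irreducible polynomial, then $P(x_n,T)$ is irreducible, with the generic Galois group, for all $n$ outside a set of Banach density zero (Corollary~\ref{henon}).
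The same holds for invertible recurrences of any order with a leading term (Theorem~\ref{recurrences}).
In both cases the analogue of Pisot's conjecture follows.
When $f$ is not invertible, or $X$ is not simply connected, progressions do occur. We show that they account for all but a set of density zero, for every generic orbit of an endomorphism of an affine surface whose dynamical degree exceeds its topological degree (Theorem~\ref{general}).
So we obtain the statement of Cahn, Jones and Spear for these maps with an exceptional set of density zero. We do not prove that this set is always finite.

The geometric idea comes from Moosa and Pillay~\cite[Section~2]{mp}.
They show that a simply connected compact complex manifold of dimension at least two with no proper positive-dimensional subvarieties has no correspondences other than graphs of automorphisms. A branch locus would be a divisor, by purity, and there are no divisors.
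A H\'enon map has no {\em periodic} divisors, and the plane is simply connected. So the same reasoning shows that the pull-backs of a nontrivial cover by the iterates of $f$ are all different.
(Invariant branch loci of H\'enon maps are also exploited in~\cite{gz}.)
We then show that an orbit can lift to only boundedly many of these pull-backs at once. It escapes to infinity along a valuation with a small local Galois group, so many different covers create many branches at infinity, and too many branches contradict the product formula.

This last step is Runge's method, in the spirit of~\cite{bombieri,levin}.
Attracting valuations at infinity go back to Favre and Jonsson~\cite{fj}, and were combined with the integrality of orbits by Xie~\cite{xie17}.
Siu's inequality is used to control heights along orbits in~\cite{mw,xie24}, and the growth estimate in Proposition~\ref{surfaces} is an argument from those papers.
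Treating heights on an ultrapower as a functional on divisors is the viewpoint of~\cite{gvf}.
For heights we refer the reader to~\cite{bg}, and for valuations to~\cite{ep}.

\smallskip

Throughout, $k$ is a number field, $X\subseteq\AA^M_k$ is a geometrically integral closed subvariety of dimension $N\geq 2$, and $f:X\to X$ is a dominant morphism, of degree $e$.
We fix $x\in X(k)$ and put $x_n=f^n(x)$.
The absolute values $|\cdot|_w$ of $k$ are normalised to satisfy the product formula. For a tuple $z$ from $k$ we write $\|z\|_w=\max_l|z_l|_w$ and $h(z)=\sum_w\log^+\|z\|_w$, and we set $h_n=h(x_n)$.
We fix a finite set $S$ of places, containing the archimedean ones, outside which $x$ and the coefficients of $f$ are integral.
So only the places in $S$ contribute to $h_n$.

\begin{definition}
The orbit is {\em generic} if each proper closed subset of $X$ contains $x_n$ for only finitely many $n$.
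A set $R\subseteq\NN$ is {\em sparse} if there is an $r$ such that, for any distinct $i_1,\dots,i_r\in\NN$, only finitely many $n$ satisfy $n+i_1,\dots,n+i_r\in R$.
\end{definition}

If $R$ is sparse then all but finitely many intervals of any given length contain fewer than $r$ of its elements. In particular $R$ has Banach density zero.
A finite union of sparse sets is sparse.
For a generic orbit $h_n\to\infty$, by Northcott's theorem.

\begin{fact}[\cite{bell,xie17}]
\label{dml}
Suppose that $f$ is an automorphism, or that $X=\AA^2$.
For every closed $Z\subseteq X$, the set $\{n:x_n\in Z\}$ is the union of a finite set and finitely many arithmetic progressions.
Hence a Zariski dense orbit is generic.
\end{fact}

Choose generic points $a_i$ of $X$ over $k$, for $i\in\ZZ$, with $a_{i+1}=f(a_i)$.
Let $K_i=k(a_i)$, so that $[K_i:K_{i+1}]=e$, and let $K=\bigcup_iK_i$.
Let $\sigma$ be the automorphism of $K$ over $k$ with $\sigma(a_i)=a_{i+1}$.
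When $f$ is an automorphism, $K$ is just $k(X)$.

Suppose the orbit is generic.
Each $b\in K$ has the form $g(a_i)$ with $g\in k(X)$, and we put $b(n)=g(x_{n+i})$.
For large $n$ this is well defined, it is nonzero if $b\neq0$, and $(\sigma b)(n)=b(n+1)$.
A monic $P\in K[T]$ thus has specialisations $P_n\in k[T]$, and we let
$$R(P)=\{n: P_n\text{ has a root in }k\},$$
which is defined up to a finite set.

\begin{definition}
A monic irreducible $P\in K[T]$ is {\em periodic} if, for some $m>0$, the fields $K[T]/(P)$ and $K[T]/(P^{\sigma^m})$ are isomorphic over $K$.
\end{definition}

We next recall some intersection theory.
Let $b=(b_1,\dots,b_t)$ be a tuple from $\overline K$.
Take a finite extension $F$ of $K_0$ containing $b$, and a normal projective model $V$ of $F$ on which $(1:b_1:\dots:b_t)$ is a morphism.
The pull-back of the hyperplane at infinity is a nef Cartier divisor $\pol(b)$. Its coefficient along a prime divisor $Z$ is $\max_l\,\max(0,-\ord_Zb_l)$.
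We identify divisors with their pull-backs to larger models, and divide intersection numbers by $[F:K_0]$.
These numbers are then independent of the model, and are unchanged when a $K_0$-automorphism of $\overline K$ is applied to all the tuples involved.

Put $H_i=\pol(a_i)$ and $H=H_0$. These divisors are nef and big.
For $j\geq 0$ let $\delta_l(j)=H_j^l\cdot H^{N-l}$, and write $\delta_0=H^N$.
Applying $\sigma^j$ shows that
\begin{equation}
\label{shift}
H_{-j}^{N-l}\cdot H^l=e^{-j}\delta_l(j).
\end{equation}
The {\em dynamical degree} of $f$ is $\lambda(f)=\lim_j\delta_1(j)^{1/j}$.
For $X=\AA^N$, the number $\delta_1(j)$ is the usual degree of the polynomial map $f^j$.

\begin{fact}[{\cite[Theorem~2.2.15 and Section~1.6]{laz}}]
\label{siu}
Let $A$ and $B$ be nef $\QQ$-Cartier divisors on a projective variety of dimension $N$.
\begin{itemize}
\item[(a)] If $A^N>N\,A^{N-1}\cdot B$ then $A-B$ is big.
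\item[(b)] The sequence $A^l\cdot B^{N-l}$, for $0\leq l\leq N$, is log-concave.
\end{itemize}
\end{fact}

Assume again that the orbit is generic, and let $\UU$ be a non-principal ultrafilter on $\NN$.
The map $b\mapsto(b(n))_n$ embeds $K$ in the ultrapower $k^{\NN}/\UU$.
Let $\Omega$ be the relative algebraic closure of $K$ in this ultrapower, viewed inside $\overline K$. We write $(b(n))_n$ for a representative of any $b\in\Omega$.
For a rational combination $D=\sum_l q_l\pol(b_l)$ of polar divisors of tuples from $\Omega$, put
$$\beta(D)=\lim_{\UU}\frac{1}{h_n}\sum_l q_l\,h\big(b_l(n)\big).$$
To interpret this, let $V$ be a model of a finitely generated subfield of $\Omega$ on which $D$ is defined.
The generic point of $V$ is represented by a sequence $y_n\in V(k)$ that avoids any given proper closed subset for $\UU$-almost all $n$. In particular $V$ is geometrically integral. The sum above is a Weil height of $y_n$ relative to $D$.
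Hence $\beta(D)\geq0$ whenever $D$ is big.
As $\beta(H)=1$, and $CH\pm D$ is big for large $C$, the limit $\beta(D)$ is always finite.

\begin{definition}
Let $\epsilon_j=\limsup_n h_{n-j}/h_n$.
The orbit is {\em fast} if it is generic and $\liminf_j\epsilon_j^2\,\delta_2(j)=0$.
\end{definition}

Along a fast orbit all heights are dictated by geometry.

\begin{lemma}
\label{heights}
Suppose the orbit is generic, and let $D$ be as above.
There is a constant $C_1$ such that, for all $j\geq0$,
$$\left|\,\beta(D)-\frac{H_{-j}^{N-1}\cdot D}{H_{-j}^{N-1}\cdot H}\,\right|\leq C_1\,\epsilon_j\,\delta_2(j)^{1/2}.$$
\end{lemma}

\begin{proof}
Write $D=D'-D''$, where $D'$ and $D''$ are non-negative combinations of polar divisors, and choose an integer $C$ such that $CH-D'-D''$ is big.
Put $L=H_{-j}$ and $c_j=(L^{N-1}\cdot D)/(L^{N-1}\cdot H)$, so that $|c_j|\leq C$.
The divisors
$$E=D'+CH,\qquad E'=D''+(C+c_j)H$$
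are nef. We have $E-E'=D-c_jH$, and so $L^{N-1}\cdot(E-E')=0$.
Both $3CH-E$ and $3CH-E'$ are pseudo-effective. Hence a product of $L^{N-l}$ with $l$ factors taken from $\{E,E'\}$ lies between $0$ and $(3C)^lL^{N-l}\cdot H^l$.
By~(\ref{shift}) and Fact~\ref{siu}(b), for $l\geq2$,
$$\frac{L^{N-l}\cdot H^l}{L^N}=\frac{\delta_l(j)}{\delta_0}\leq\Big(\frac{\delta_2(j)}{\delta_0}\Big)^{l/2}.$$
Now let $s>0$ be rational. In the following expansion the terms in $s^{N-1}$ cancel, leaving
$$(sL+E)^N-N(sL+E)^{N-1}\cdot E'=s^NL^N\Big(1+O\Big(\sum_{l=2}^N\big(s^{-2}\delta_2(j)\big)^{l/2}\Big)\Big).$$
The implied constant is independent of $j$ and $s$.
So there is a $C_1$ such that this is positive whenever $s>C_1\delta_2(j)^{1/2}$.
For such $s$ the divisor $sL+D-c_jH$ is big, by Fact~\ref{siu}(a). Since $\beta(L)\leq\epsilon_j$, we get $\beta(D)-c_j\geq-s\epsilon_j$.
Let $s$ decrease to $C_1\delta_2(j)^{1/2}$, and repeat the argument with $-D$.
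\end{proof}

For $w\in S$ and nonzero $b\in\Omega$ define
$$v_w(b)=-\lim_{\UU}\frac{\log|b(n)|_w}{h_n}.$$
This is finite because $\big|\log|b(n)|_w\big|\leq h(b(n))$.
As $h_n\to\infty$, it is a real valuation on $\Omega$, possibly trivial, which is trivial on $k$.
For a tuple $b$ write $v_w^-(b)=\max_l\,\max(0,-v_w(b_l))$.
The orbit is $S$-integral, so
\begin{equation}
\label{mass}
\beta(H_i)=\sum_{w\in S}v_w^-(a_i).
\end{equation}
For a field $K\subseteq F\subseteq\Omega$, let $\Sigma(F)$ be the set of equivalence classes of the restrictions $v_w|_F$, where $w\in S$ and $v_w^-(a_0)>0$.
It has at most $|S|$ elements, and it is non-empty by~(\ref{mass}).

For $b\in\overline K$ put
$$D_b=\pol(b)+H-\pol(b,a_0).$$
This is the coefficient-wise minimum of $\pol(b)$ and $H$.
If $b\in\Omega$, the corresponding combination of heights is $\sum_w\min(\log^+|b(n)|_w,\log^+\|x_n\|_w)$. Only the places in $S$ contribute, so
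$\beta(D_b)=\sum_{w\in S}\min\big(v_w^-(b),v_w^-(a_0)\big)$.
Therefore, for $b\in F$,
\begin{equation}
\label{test}
\beta(D_b)=0\quad\Longleftrightarrow\quad v(b)\geq0\text{ for all }v\in\Sigma(F).
\end{equation}

\begin{lemma}
\label{invariant}
Suppose the orbit is fast.
Then $\Sigma:=\Sigma(K)$ does not depend on $\UU$, and it is permuted by $v\mapsto v\circ\sigma$.
\end{lemma}

\begin{proof}
By Lemma~\ref{heights}, $\beta(D_b)$ is independent of $\UU$ for $b\in K$.
By~(\ref{test}) the same is true of the intersection of the valuation rings of the members of $\Sigma$.
By weak approximation this intersection determines $\Sigma$.

Let $\UU'$ be the image of $\UU$ under $n\mapsto n+1$, with associated valuations $v'_w$.
On $K$ we have $v'_w=\beta(H_1)^{-1}\,v_w\circ\sigma$, where $\beta(H_1)>0$ because $H_1$ is big.
If $v'_w$ is negative on a co-ordinate of $a_0$ then $v_w$ is negative on a co-ordinate of $a_1=f(a_0)$, and hence on a co-ordinate of $a_0$.
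So $\Sigma\subseteq\{v\circ\sigma:v\in\Sigma\}$. These two finite sets have the same size, so they are equal.
\end{proof}

The following condition plays the role that a dominant root plays for power sums.

\begin{definition}
The orbit is {\em dominated} if it is fast and some $v\in\Sigma$ has residue field algebraic over $k$.
\end{definition}

\section{A warm-up: automorphisms of affine space}

We begin with the argument of Moosa and Pillay, in its dynamical form.

\begin{lemma}
\label{purity}
Suppose $f$ is an automorphism of $X=\AA^N$ with no periodic hypersurface, and that the orbit is generic.
If $P\in K[T]$ is monic, irreducible, periodic and of degree at least two, then $R(P)$ is finite.
\end{lemma}

\begin{proof}
Let $Y\to\AA^N$ be the normalisation of $\AA^N$ in $K[T]/(P)$, and let $B$ be its branch locus.
The cover attached to $P^{\sigma^m}$ is the pull-back of $Y$ by $f^m$. So periodicity gives $f^{-m}(B)=B$ for some $m>0$.
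By the Zariski--Nagata purity theorem every component of $B$ is a hypersurface. Hence $B$ is empty and $Y\to\AA^N$ is \'etale.
As $\AA^N_{\bar k}$ is simply connected, $Y_{\bar k}$ is a disjoint union of $\deg P\geq2$ copies of it.
Thus $Y$ is connected but not geometrically connected, and so has no $k$-point.
But for large $n$ a root of $P_n$ in $k$ gives a $k$-point of $Y$ above $x_n$.
\end{proof}

So it is the non-periodic polynomials that matter.
The next three results deal with them. They hold for any $X$ and $f$, and will be used again in Section~3.
The first is our form of Runge's theorem: a lift of the orbit must visit every branch at infinity.

\begin{lemma}
\label{runge}
Suppose the orbit is fast, and let $F\subseteq\Omega$ be a finite extension of $K$.
Every extension to $F$ of a valuation $v\in\Sigma$ belongs to $\Sigma(F)$.
In particular $v$ has at most $|S|$ extensions to $F$.
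\end{lemma}

\begin{proof}
Suppose $u$ extends $v$ and is not in $\Sigma(F)$.
By weak approximation there is a $b\in F$ with $u(b)<0$, on which all members of $\Sigma(F)$ are non-negative.
By~(\ref{test}), $\beta(D_b)=0$.
Since $b$ is not integral over the valuation ring of $v$, some coefficient $c\in K$ of its minimal polynomial has $v(c)<0$.
By~(\ref{test}) again, $\beta(D_c)>0$.

Let $b_1,\dots,b_p\in\overline K$ be the conjugates of $b$ over $K$.
Up to sign, $c$ is an elementary symmetric function of them. So $\pol(c)\leq\sum_l\pol(b_l)$ on a common model.
Taking minima with $H$ gives $D_c\leq\sum_lD_{b_l}$.
Conjugation over $K$ fixes every $a_i$, so $H_{-j}^{N-1}\cdot D_{b_l}=H_{-j}^{N-1}\cdot D_b$ for all $l$ and $j$.
As $H_{-j}$ is nef, it follows that
$$H_{-j}^{N-1}\cdot D_c\leq p\,H_{-j}^{N-1}\cdot D_b.$$
Divide by $H_{-j}^{N-1}\cdot H$, and let $j$ run through a sequence on which $\epsilon_j^2\delta_2(j)\to0$.
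Lemma~\ref{heights} yields $\beta(D_c)\leq p\,\beta(D_b)=0$, a contradiction.
\end{proof}

We will use two standard results on valued fields.

\begin{fact}[{\cite[Section~3.4 and Chapter~5]{ep}}]
\label{valued}
\ 
\begin{itemize}
\item[(a)] Let $v$ be a valuation, trivial on $k$, on a field of transcendence degree $N$ over $k$.
The rational rank of the value group plus the transcendence degree of the residue field over $k$ is at most $N$.
If equality holds and the field is finitely generated over $k$, then the value group is finitely generated.
\item[(b)] If a henselian field has an algebraically closed residue field of characteristic zero, then all its finite extensions are abelian.
\end{itemize}
\end{fact}

Although the translates of a cover may all be different, they look alike at infinity.

\begin{lemma}
\label{local}
Suppose the orbit is fast and $v\in\Sigma$ has residue field algebraic over $k$. Let $\widehat K$ be the completion of $K$ at $v$.
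For every monic $P\in K[T]$ there is a finite extension $M$ of $\widehat K$ in which $P^{\sigma^i}$ splits for all $i\geq0$.
\end{lemma}

\begin{proof}
By Lemma~\ref{invariant} there is an $m>0$ such that $v\circ\sigma^m$ is equivalent to $v$.
Then $\sigma^m$ extends by continuity to $\widehat K$, and from there to an automorphism $\tau$ of an algebraic closure of $\widehat K$.
Let $\Gamma=v(K^\times)$ and $q=(\deg P)!$.
As $\Gamma$ is torsion-free of finite rational rank, $\Gamma/q\Gamma$ is finite.
Choose $g_1,\dots,g_t\in K^\times$ whose values generate it.

The compositum $E=\widehat K\bar k$ is henselian, with residue field $\bar k$ and value group $\Gamma$.
By Hensel's lemma the units of its valuation ring are $q$-th powers. So the $g_l$ generate $E^\times$ modulo $q$-th powers.
By Fact~\ref{valued}(b) and Kummer theory, every polynomial over $E$ of degree $\deg P$ splits in $E(g_1^{1/q},\dots,g_t^{1/q})$. Every element of $E$ also has a $q$-th root there.
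We can therefore choose a finite Galois extension $k'$ of $k$, containing the $q$-th roots of unity, such that the field
$$M=\widehat Kk'\big(g_1^{1/q},\dots,g_t^{1/q}\big)$$
splits $P,P^\sigma,\dots,P^{\sigma^{m-1}}$ and contains a $q$-th root of each $\sigma^m(g_l)$.
Now $\tau$ preserves $\widehat K$ and $k'$, and sends each $g_l^{1/q}$ into $M$.
So $\tau(M)\subseteq M$, and all the $P^{\sigma^i}$ split in $M$.
\end{proof}

\begin{proposition}
\label{sparse}
Suppose the orbit is dominated, and let $P\in K[T]$ be monic and irreducible.
\begin{itemize}
\item[(a)] If $P$ is not periodic then $R(P)$ is sparse.
\item[(b)] If $P$ has more than $|S|$ irreducible factors over the completion of $K$ at some member of $\Sigma$, then $R(P)$ is finite.
\end{itemize}
\end{proposition}

\begin{proof}
Fix $v\in\Sigma$ with residue field algebraic over $k$. Let $M$ be given by Lemma~\ref{local}, and put $C=|S|\cdot[M:\widehat K]$.
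Suppose that $i_1,\dots,i_r\in\NN$ are distinct, and that infinitely many $n$ satisfy $n+i_1,\dots,n+i_r\in R(P)$.
Take $\UU$ to contain the set of these $n$. By Lemma~\ref{invariant} this choice does not affect $\Sigma$.
Since $(P^{\sigma^i})_n=P_{n+i}$, each $P^{\sigma^{i_l}}$ has a root $b_l\in\Omega$.
Let $F=K(b_1,\dots,b_r)$.

The algebra $F\otimes_K\widehat K$ is a product of fields, one for each extension of $v$ to $F$.
There are at most $|S|$ factors, by Lemma~\ref{runge}.
Each is generated over $\widehat K$ by roots of the $P^{\sigma^{i_l}}$, and so embeds in $M$.
Hence $[F:K]\leq C$.
An intermediate field of $F/K$ is determined by the minimal polynomial over it of a fixed primitive element, so there are at most $2^C$ intermediate fields.
If $P$ is not periodic then the fields $K(b_l)$ are pairwise non-isomorphic over $K$, and so $r\leq2^C$.
This proves~(a).

For~(b), suppose $R(P)$ is infinite and take $\UU$ to contain it. Then $P$ has a root $b\in\Omega$, and Lemma~\ref{runge} applied to $K(b)$ bounds the number of factors by $|S|$.
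\end{proof}

Combining this with purity gives the irreducibility theorem.

\begin{proposition}
\label{hit}
Suppose $f$ is an automorphism of $\AA^N$ with no periodic hypersurface, and that the orbit is dominated.
\begin{itemize}
\item[(a)] Let $P\in k(\AA^N)[T]$ be monic and separable.
For all $n$ outside a sparse set, the Galois group of $P_n$ over $k$ is isomorphic, as a permutation group of the roots, to that of $P$ over $k(\AA^N)$.
In particular, if $P$ is irreducible then so are these $P_n$.
\item[(b)] Let $g\in k(\AA^N)$ and $\ell\geq2$. If $g(x_n)$ is an $\ell$-th power in $k$ for all $n$ in a set that is not sparse, then $g$ is an $\ell$-th power in $k(\AA^N)$.
\end{itemize}
\end{proposition}

\begin{proof}
By Lemma~\ref{purity} and Proposition~\ref{sparse}(a), $R(P')$ is sparse for every monic irreducible $P'$ of degree at least two.
Applying this to the irreducible factors of $T^\ell-g$ proves~(b).

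For~(a), let $G$ be the Galois group of $P$.
For each proper subgroup $G'$, choose a monic irreducible polynomial $P_{G'}$ defining the fixed field of $G'$. It has degree $[G:G']\geq2$.
For large $n$ the Galois group of $P_n$ is a subgroup of $G$, defined up to conjugacy. If this subgroup is $G'\neq G$ then $n\in R(P_{G'})$; see~\cite[Section~3.3]{serre}.
So the exceptional $n$ lie in a finite union of sparse sets.
\end{proof}

We now describe a class of sequences for which the hypotheses can be checked by hand.

\begin{definition}
\label{leading}
A {\em recurrence with a leading term} is a sequence $(u_n)$ in $k$ satisfying
$$u_{n+N}=c\,u_{n+N-1}^d+Q(u_n,\dots,u_{n+N-1})$$
and $\limsup_n h(u_n)/d^n>0$. Here $N,d\geq2$, $c\in k^\times$, and $Q\in k[T_0,\dots,T_{N-1}]$ has total degree less than $d$ and involves $T_0$.
It is {\em invertible} if $Q$ is the sum of a nonzero constant multiple of $T_0$ and a polynomial in $T_1,\dots,T_{N-1}$.
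\end{definition}

The points $x_n=(u_n,\dots,u_{n+N-1})$ then form an orbit of a dominant map $f:\AA^N\to\AA^N$, which is an automorphism in the invertible case.
An example is the sequence $0,1,1,2,5,27,734,\dots$ defined by $u_{n+2}=u_{n+1}^2+u_n$.

\begin{lemma}
\label{weights}
The orbit attached to a recurrence with a leading term is dominated.
If the recurrence is invertible then $f$ has no periodic hypersurface.
\end{lemma}

\begin{proof}
For $w\in S$ put $m_n=\log^+\|x_n\|_w$.
As $m_{n+1}\leq d\,m_n+O(1)$, the limit $G_w=\lim_n m_n/d^n$ exists.
So $h_n/d^n\to\sum_{w\in S}G_w$, and this is positive by hypothesis. In particular $\epsilon_j=d^{-j}$.
Fix $w$ with $G_w>0$.
For large $n$ we have $m_{n+1}>m_n$, so the largest co-ordinate of $x_{n+1}$ is the one that does not occur in $x_n$.
Hence $d^{-n}\log|u_n|_w$ tends to some $\gamma>0$.

Write $a_i=(t_i,\dots,t_{i+N-1})$, and let $A=k[t_j:j\in\ZZ]$. Its fraction field is $K$.
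Replacing $t_j^d$ by $c^{-1}\big(t_{j+1}-Q(t_{j-N+1},\dots,t_j)\big)$ lowers the total degree of a monomial.
So every $g\in A$ can be rewritten as a linear combination of {\em reduced} monomials $\prod_jt_j^{\nu_j}$, in which $0\leq\nu_j<d$ for all $j$.
For large $n$ this rewriting remains valid when $u_{n+j}$ is substituted for $t_j$.
Give such a monomial the weight $\sum_j\nu_jd^j$.
Distinct reduced monomials have distinct weights, by uniqueness of finite expansions in base $d$.
So if $g\neq0$ then the term of largest weight, say of weight $\wt(g)$, dominates all the others at $w$. That is, $g(n)\neq0$ for large $n$, and
$$d^{-n}\log|g(n)|_w\longrightarrow\gamma\,\wt(g).$$
It follows that the orbit is generic, and that $v_w$ is a positive multiple of $-\wt$ on $A$.
Two elements of $A$ with the same weight have the same leading monomial. So the residue field of $v_w$ on $K$ is $k$.

A general affine subspace of codimension two can be defined by two equations, one of which omits the last co-ordinate.
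Its preimage under $f$ is then defined by equations of degrees $1$ and $d$, so $\delta_2(1)\leq d$.
For rational self-maps of $\PP^N$ the degrees $\delta_l(j)$ are submultiplicative in $j$~\cite{rs}. Hence $\delta_2(j)\leq d^j$ and $\epsilon_j^2\delta_2(j)\leq d^{-j}$.
So the orbit is fast, and therefore dominated.

Finally, suppose $f$ is invertible and has a periodic hypersurface. Then it has a reduced one defined over $k$, say with equation $g$, and $\sigma^mg$ is a constant multiple of $g$ for some $m>0$.
This is impossible, since $\wt(\sigma^mg)=d^m\wt(g)$ and a non-constant $g$ has positive weight.
\end{proof}

Proposition~\ref{hit} and Lemma~\ref{weights} together give:

\begin{theorem}
\label{recurrences}
Let $(u_n)$ be an invertible recurrence with a leading term, of order $N$, over a number field $k$.
Let $P\in k(T_0,\dots,T_{N-1})[T]$ be monic and irreducible.
Then for all $n$ outside a sparse set, $P(u_n,\dots,u_{n+N-1},T)$ is irreducible over $k$ and has the same Galois group as $P$.
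If $g\in k(T_0,\dots,T_{N-1})$, and $g(u_n,\dots,u_{n+N-1})$ is an $\ell$-th power in $k$ for a set of $n$ of positive upper Banach density, then $g$ is an $\ell$-th power.
\end{theorem}

\section{The general case}

We now allow $X$ to have \'etale covers and $f$ to be non-invertible.
Lemma~\ref{purity} is then unavailable, and a nontrivial cover can contain lifts of the whole orbit, as $f:X\to X$ itself does from $x_1$ onwards.
There are two things to do: account for the periodic polynomials, and find the valuation at infinity without the help of an explicit basis.

\begin{lemma}
\label{periodic}
Suppose the orbit is generic and $P\in K[T]$ is monic, irreducible and periodic.
Then $R(P)$ is the union of a finite set and finitely many arithmetic progressions.
\end{lemma}

\begin{proof}
Periodicity gives $m>0$ and $G,G'\in K[T]$ such that $P^{\sigma^m}$ divides $P\circ G$, and $P$ divides $P^{\sigma^m}\circ G'$.
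These relations specialise for all large $n$. So $P_n$ has a root in $k$ if and only if $P_{n+m}$ does.
\end{proof}

On surfaces, the existence of a suitable valuation follows from a comparison of degrees.

\begin{proposition}
\label{surfaces}
Suppose $N=2$ and $\lambda(f)>e$.
Then every generic orbit is dominated.
\end{proposition}

\begin{proof}
We first show that the orbit is fast.
Since $\delta_1(j)=\lambda(f)^{j+o(j)}$, we can fix $j\geq1$ with $\delta_1(2j)>8e^j\delta_1(j)$.
Let $A=H_j+e^jH_{-j}$.
As in~(\ref{shift}), $H_j\cdot H_{-j}=e^{-j}\delta_1(2j)$ and $H_{-j}\cdot H=e^{-j}\delta_1(j)$. Thus
$$A^2\geq2\delta_1(2j),\qquad A\cdot H=2\delta_1(j).$$
By Fact~\ref{siu}(a), $A-4e^jH$ is big.
So $\beta(A)\geq4e^j$ for every choice of $\UU$. Hence, for all large $n$,
$$h_{n+j}+e^jh_{n-j}\geq3e^jh_n.$$
If $n$ is large and $h_{n-j}\leq h_n$, this gives $h_{n+j}\geq2e^jh_n$, and in particular $h_n\leq h_{n+j}$.
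As $h_n\to\infty$, every residue class modulo $j$ contains arbitrarily large $n$ with $h_{n-j}\leq h_n$.
By induction we obtain
\begin{equation}
\label{growth}
h_{n+j}\geq2e^jh_n\quad\text{for all large }n.
\end{equation}
Therefore $\epsilon_{jt}\leq(2e^j)^{-t}$ for all $t\geq1$.
On a surface $\delta_2(jt)=e^{jt}\delta_0$, so $\epsilon_{jt}^2\delta_2(jt)\to0$. The orbit is fast.

By Lemma~\ref{invariant} there is a positive multiple $m$ of $j$ such that $\sigma^m$ fixes every class in $\Sigma$.
Let $S'$ be the set of $w\in S$ with $v_w^-(a_0)>0$.
For $w\in S'$ we have $v_w\circ\sigma^m=\rho_wv_w$ on $K$, for some $\rho_w>0$.
For $w\in S\setminus S'$ we have $v_w^-(a_m)=0$, since $a_m$ is a polynomial in $a_0$.
So~(\ref{mass}) and~(\ref{growth}) give
$$\sum_{w\in S'}v_w^-(a_0)=1,\qquad\sum_{w\in S'}\rho_w\,v_w^-(a_0)=\beta(H_m)>e^m.$$
Hence $\rho_w>e^m$ for some $w\in S'$. Write $v=v_w|_K$ and $\rho=\rho_w$.

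Suppose the residue field of $v$ is not algebraic over $k$.
As $K$ is algebraic over $K_0$, the same is true of the residue field of $v|_{K_0}$.
By Fact~\ref{valued}(a) the group $\Gamma_0=v(K_0^\times)$ is then infinite cyclic.
Its subgroup $v(K_m^\times)$ equals $\rho\,\Gamma_0$, and so has index $\rho$.
But a ramification index is at most the degree, so $\rho\leq[K_0:K_m]=e^m$.
This contradiction completes the proof.
\end{proof}

We can now prove the main theorem.

\begin{theorem}
\label{general}
Let $k$ be a number field, and suppose that one of the following holds.
\begin{itemize}
\item[(i)] $X$ is a geometrically integral affine surface, $f$ is a dominant endomorphism with $\lambda(f)>\deg f$, and the orbit of $x\in X(k)$ is generic. (If $f$ is an automorphism, or if $X=\AA^2$, it suffices that the orbit be Zariski dense.)
\item[(ii)] $(x_n)$ is the orbit attached to a recurrence with a leading term, invertible or not.
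\end{itemize}
Let $\pi:Y\to X$ be a morphism of finite type with finite generic fibre.
Then
$$\{n\in\NN:x_n\in\pi(Y(k))\}$$
is the union of finitely many arithmetic progressions and a sparse set.
\end{theorem}

\begin{proof}
The orbit is dominated, by Fact~\ref{dml} and Proposition~\ref{surfaces} in case~(i), and by Lemma~\ref{weights} in case~(ii).
We may assume that $Y$ is reduced.
Over a suitable dense open subset of $X$, it is a finite disjoint union of covers, each defined by a monic polynomial over $K_0$.
The orbit eventually stays in that open set.
Factor these polynomials over $K$. Up to a finite set, the set in question is then a finite union of sets $R(P)$ with $P\in K[T]$ monic and irreducible.
Apply Lemma~\ref{periodic} to those $P$ that are periodic, and Proposition~\ref{sparse}(a) to the others.
\end{proof}

For automorphisms, branch loci tell us when there are no progressions.

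\begin{corollary}
\label{ramified}
Let $f$ be an automorphism of a normal, geometrically integral affine surface $X$ over a number field $k$, with $\lambda(f)>1$. Let $x\in X(k)$ have a Zariski dense orbit.
Let $\pi:Y\to X$ be finite and surjective, with $Y$ normal and integral, and suppose that $\pi$ is ramified over some curve that is not $f$-periodic.
Then $\{n:x_n\in\pi(Y(k))\}$ is sparse.
In particular the orbit is not covered by the rational points of finitely many such covers.
\end{corollary}

\begin{proof}
Let $P$ be a monic irreducible polynomial defining $k(Y)$ over $K=k(X)$.
If $P$ were periodic, some iterate of $f$ would permute the finitely many branch curves of $\pi$.
So it is not, and we conclude by Fact~\ref{dml} and Propositions~\ref{surfaces} and~\ref{sparse}(a).
\end{proof}

This applies, for instance, to the automorphisms of positive entropy of the Markoff surface.
For the plane, no hypothesis on the cover or on the density of the orbit is needed.

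\begin{corollary}
\label{henon}
Let $f$ be an automorphism of $\AA^2$ over a number field $k$ with $\lambda(f)>1$, and let $x\in\AA^2(k)$ be non-periodic.
\begin{itemize}
\item[(a)] If $P\in k(\AA^2)[T]$ is monic and irreducible, then for all $n$ outside a sparse set, $P(x_n,T)$ is irreducible over $k$ and has the same Galois group as $P$.
\item[(b)] If $g\in k(\AA^2)$, and $g(x_n)$ is an $\ell$-th power in $k$ for a set of $n$ of positive upper Banach density, then $g$ is an $\ell$-th power in $k(\AA^2)$.
\end{itemize}
\end{corollary}

\begin{proof}
Over $\mathbb C$ the map $f$ is conjugate to a composition of generalised H\'enon maps~\cite{fm}, and such a composition leaves no algebraic curve invariant~\cite[Proposition~4.2]{bs}.
The same applies to the iterates of $f$, so there is no periodic curve.
The closure of the infinite set $\{x_n\}$ is mapped into itself by $f$, and must therefore be the whole plane.
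By Fact~\ref{dml} and Proposition~\ref{surfaces} the orbit is dominated.
Now apply Proposition~\ref{hit}.
\end{proof}

We close with three questions that the method leaves open.
The first is whether the sparse sets above are in fact finite.
Proposition~\ref{sparse}(b) shows that they are when the cover has enough branches at infinity. For a cover with a single branch, such as a cube root along a quadratic H\'enon map, our argument needs several lifts at bounded distance from one another.
The second is whether Proposition~\ref{surfaces} holds in every dimension when the first dynamical degree exceeds the second.
The results of Section~1, and Proposition~\ref{sparse}, are valid in any dimension, and the main obstacle is to show that the residue field at infinity is algebraic.
The third concerns single orbits on projective varieties. There the height is spread over infinitely many places, so the bound in Lemma~\ref{runge} is lost.

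\end{document}
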